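\documentclass[pre,onecolumn,amsmath,amssymb]{revtex4}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{Fluctuating Fronts as Correlated Extreme Value Problems:
Gaussian Statistics at All Reaction Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The position of the rightmost particle in a front is the maximum of many
strongly dependent random variables. We determine its long-time law for
the fermionic reaction-diffusion system A$\leftrightharpoons$A$+$A, for
every hopping rate and all positive birth and death rates. The law is
Gaussian, site by site, with strictly positive speed and diffusion
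coefficient. Every cumulant is an affine function of time up to an
exponentially small error, and this yields the leading correction to the
Gaussian. The proof rests on a local entropy balance and needs no closure
assumption, monotonicity or small parameter. It also covers the
one-dimensional Fredrickson--Andersen model at every vacancy density,
where Gaussian front fluctuations were known only at high density, and it
proves the conjectured convergence of that model to equilibrium. For the
bosonic clock model with any fixed number of clocks, we show that
deviations from the Gaussian are transient.
\end{abstract}

\maketitle

\section{Introduction\label{sec1}}

The possible limit laws for the maximum of independent, identically
distributed random variables have long been classified. For strongly
dependent variables there is no such classification, and one relies on
models in which the law of the maximum can be determined. Panja
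\cite{panja} pointed out that fronts made of particles supply such models.
The front position $k_f(t)$ is the largest of the particle coordinates,
and the object of interest is its distribution $P_{k_f}(t)$.

Two systems were considered in Ref.~\cite{panja}. The first is the
reaction A$\leftrightharpoons$A$+$A with exclusion, with hopping rate $D$,
birth rate $\varepsilon$ and death rate $W$. There a Gaussian law was
obtained by treating the probability that the site behind the leading
particle is occupied, given the position of that particle, as a constant
(see also Ref.~\cite{pts}). This assumption turns the leading particle
into a random walk with independent steps. The simulations of Kumar and
Tripathy \cite{kumar}, however, show correlated steps unless $W=D$. The
second system is the clock model \cite{ramses}. Its simulations in
Ref.~\cite{panja} gave a skewed curve, which was interpreted as a
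non-Gaussian scaling form.

Exact results for the first system exist in two special cases. The case
$W=D$ was solved by ben-Avraham \cite{ba}. For $W=0$ the stationary front
was constructed by Bramson {\it et al.} \cite{bramson}, and an invariance
principle is due to Cammarota and Ferrari \cite{cf}. Central limit
theorems are also known for irreversible reactions of the type
X$+$Y$\to2$X \cite{cqr,jmr}. We know of none for $0<W\ne D$.

For reversible reactions the difficulty is that particles behind the
leader can kill it. When $W>D$, additional particles may therefore slow
the front down, and monotone couplings are unavailable. The same
difficulty arises in kinetically constrained models. For the East model it
was overcome by using the orientation of the constraint
\cite{blondel,glm}. The result closest to ours is that of Blondel,
Deshayes and Toninelli \cite{bdt} for the Fredrickson--Andersen one-spin
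facilitated (FA-1f) model. By comparison with a contact process, they
proved a central limit theorem for the front when the vacancy density $q$
exceeds a threshold $\bar q\approx0.76$. They also showed that the profile
behind the front converges, with an error $\exp[-c\,e^{(\ln t)^{1/4}}]$.
At small $q$, even convergence to equilibrium from a single vacancy has
remained a conjecture (Conjecture~1 of Ref.~\cite{mst}; see also
Ref.~\cite{gm}).

In Sec.~\ref{sec2} we remove these restrictions on the rates, for a class
of models containing both A$\leftrightharpoons$A$+$A and FA-1f. The
conclusion is also stronger than a central limit theorem. We obtain
$P_{k_f}(t)$ at each site together with its first correction, the
asymptotics of all cumulants, and exponentially fast convergence of the
profile. The FA-1f conjecture follows as a corollary. In Sec.~\ref{sec3}
we show that the clock model has a Gaussian limit too.
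Section~\ref{sec4} discusses what remains open.

\section{The Fermionic Model and Gaussian Behaviour of $P_{k_f}(t)$ at All
Rates\label{sec2}}

\subsection{The model and the result}

Let $\eta(z)\in\{0,1\}$ be the occupation number of site $z$. There are
three moves:
\begin{itemize}
\item[(i)] two neighbouring sites exchange their contents at rate
$D\ge0$;
\item[(ii)] an occupied site $z$ is emptied at rate
$w(\eta(z-1),\eta(z+1))$;
\item[(iii)] an empty site $z$ is filled at rate
$\lambda\,w(\eta(z-1),\eta(z+1))$.
\end{itemize}
We assume only that $\lambda>0$, that $w(0,0)=0$, and that the other three
values of $w$ are positive. The model of Ref.~\cite{panja} has
$w(i,j)=W(i+j)$ and $\lambda=\varepsilon/W$. The FA-1f model, with its
vacancies called particles, has $D=0$, $w(i,j)=(1-q)\max(i,j)$ and
$\lambda=q/(1-q)$.

The lattice is either $\mathbb Z$ or, as in Ref.~\cite{panja}, a half-line
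$[k_0,\infty)$. In the latter case the sites beyond the wall count as
empty and take part in no move. We regard $k_0$ as part of the
configuration. When we say that two configurations agree on $[m,\infty)$,
it is understood that this set lies in both lattices.

Write $X(\eta)$ for the position of the rightmost particle,
$X_t=X(\eta_t)=k_f(t)$ and $P_k(t)=\Prob(X_t=k)$.

\begin{theorem}\label{th1}
There is a function $\Lambda$, analytic in a complex disc $|\xi|<\xi_0$
and depending only on the rates, with
\[
v=\Lambda'(0)>0,\qquad \sigma^2=2D_f=\Lambda''(0)>0,
\]
such that the following hold for some $c,C>0$, uniformly over all initial
configurations $\eta$ with $X(\eta)=0$.

(a) There are uniformly bounded analytic functions $\psi_\eta$ such that,
for $|\xi|<\xi_0$,
\begin{equation}
\langle e^{\xi X_t}\rangle=e^{t\Lambda(\xi)+\psi_\eta(\xi)}
\left[1+O(e^{-ct})\right].\label{cgf}
\end{equation}
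In particular, the $j$th cumulant of $X_t$ is
$t\Lambda^{(j)}(0)+\psi_\eta^{(j)}(0)+O(e^{-ct})$ for every fixed $j$.

(b) With $\tilde k=(k-vt)/(\sigma\sqrt t)$, uniformly in $k\in\mathbb Z$,
\begin{equation}
P_k(t)=\frac{e^{-\tilde k^2/2}}{\sqrt{4\pi D_ft}}
\left[1+\frac{\psi_\eta'(0)\,\tilde k}{\sigma\sqrt t}
+\frac{\Lambda'''(0)\,(\tilde k^3-3\tilde k)}{6\sigma^3\sqrt t}\right]
+O(t^{-3/2}).\label{llt}
\end{equation}

(c) The configuration seen from the front has a limit law $\nu$ that does
not depend on $\eta$. On the $n$ sites behind the front, the total
variation distance from $\nu$ is at most $Ce^{Cn-ct}$.
\end{theorem}

The idea of the proof is thermodynamic. The moves obey detailed balance
with respect to the product measure $\pi$ of density
$\varrho=\lambda/(1+\lambda)$. Relative to $\pi$, an empty region has
entropy
\[
\kappa=\ln(1+\lambda)
\]
per site, and no region that has relaxed locally has more. A front
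dissipates relative entropy at a positive rate. A region that contains the
front for a long time and ends up empty must therefore import relative
entropy, and in one dimension too little can be imported. This forces the
front to advance (Sec.~\ref{advance}). The same balance shows that a
populated region screens the front from whatever lies behind it
(Sec.~\ref{screen}). Together these facts give a spectral gap for a
transfer operator (Secs.~\ref{transfer} and \ref{finish}).

Below, $c$ and $C$ are positive constants that depend only on the rates
and may change from line to line. Let $d_y(\eta)$ be the distance from
site $y$ to the nearest particle. Both $X_t$ and $d_y(\eta_t)$ jump only
by $\pm1$. The construction of the process from Poisson clocks gives a
constant $M\ge1$ with the usual finite-speed property:
\begin{itemize}
\item[(F)] A Poisson process of rate $M$ stochastically dominates each of
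the following: the number of jumps of $X_t$; the number of jumps of
$d_y(\eta_t)$; and the distance by which the disagreement between two
copies, run with the same clocks, advances in a given direction.
\end{itemize}
For a large time $T$ we always put
\[
\ell=\lceil\ln^2T\rceil,\qquad L=\lceil T^{0.9}\rceil .
\]

\subsection{A local entropy balance}

Bounding the entropy flux through a boundary by the dissipation near it is
an idea of Holley and Stroock \cite{hs}. It was used in
Refs.~\cite{ns,mst} to classify the stationary measures of models in our
class. We need a version that holds over a finite time, for a process
conditioned on its final state.

In this subsection the lattice is restricted to $[-R,R]$, with empty sites
outside, and all sites named lie strictly inside it. The process is then
an irreducible finite chain on the nonempty configurations, since births
lead to the full configuration and every move can be reversed. The
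estimates are uniform in $R$. In each application we take $R$ so large,
given $T$ and the initial state, that the restriction is negligible by (F).

Let $c_z(\eta,\eta')$ be the rates of the moves of {\it group} $z$, namely
the flip of site $z$ and the exchange of sites $z-1$ and $z$. They depend
only on sites $z-1,z,z+1$, and they satisfy
$\pi(\eta)c_z(\eta,\eta')=\pi(\eta')c_z(\eta',\eta)$. For a law $\mu$, let
$f_x$ be the density, with respect to $\pi$, of its marginal on $[x,R]$.
Note that $f_x\le Cf_{x+1}$. Define
\begin{gather*}
h_z=\mu\Big(\ln\frac{f_z}{f_{z+1}}\Big),\qquad
H_{x,y}=\sum_{z=x}^{y-1}h_z=\mu\Big(\ln\frac{f_x}{f_y}\Big),\\
\cE_z(f)=\frac12\sum_{\eta,\eta'}\pi(\eta)c_z(\eta,\eta')
\Big[\sqrt{f(\eta')}-\sqrt{f(\eta)}\Big]^2,\qquad
\cE_{x,y}=\sum_{x<z<y}\cE_z(f_x).
\end{gather*}
Thus $h_z$ is the mean relative entropy of site $z$ given all sites to its
right, and $0\le h_z\le C$. Since $(\sqrt a-\sqrt{a'})^2$ is jointly
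convex in $(a,a')$,
\begin{equation}
\cE_z(f_{x'})\le\cE_z(f_x)\le C\qquad\text{for }x\le x'<z.\label{mono}
\end{equation}
Let $O_z$ be the event that the sites $z+1,\ldots,z+\ell$ are all empty.

\begin{lemma}\label{static}
For every law $\mu$, every $z$ and every $y\ge x+2$,
\begin{align}
h_z&\le C\ell^2\sum_{z'=z}^{z+\ell}\cE_{z'}(f_{z-1})
+\kappa\,\mu(O_z)+C\mu\big(O_z,\,\eta(z)=1\big),\label{hbound}\\
\mu(x<X<y)&\le C\,\cE_{x,y}+C\mu(X=y-1).\label{fbound}
\end{align}
\end{lemma}

\pf Condition on the sites to the right of $z$, and let $p$ be the
conditional probability that $z$ is occupied. The conditional relative
entropy of site $z$ is at most $\kappa+p\ln(1/\varrho)$. On $O_z$ this
gives the last two terms of Eq.~(\ref{hbound}).

The relative entropy is also at most the $\chi^2$ distance, and hence at
most $C[\sqrt{p/\varrho}-\sqrt{(1-p)/(1-\varrho)}]^2$. By convexity, the
complement of $O_z$ therefore contributes at most
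\begin{equation}
C\sum_{\eta\notin O_z}\pi(\eta)
\Big[\sqrt{f_{z-1}(\eta^z)}-\sqrt{f_{z-1}(\eta)}\Big]^2,\label{flip}
\end{equation}
where $\eta^z$ is $\eta$ flipped at $z$. Let $z+j$, with $j\le\ell$, be the
first occupied site to the right of $z$. Move this particle to $z+1$, each
step being a birth followed by the death of the parent. Then flip $z$, and
move the particle back in the same way. This path joins $\eta$ to $\eta^z$
by at most $4\ell$ flips, each of rate at least $c$, and it flips no site
more than four times. For given $j$, the configuration after a given
number of flips differs from $\eta$ on a fixed set of at most four sites.
It thus determines $\eta$ and has a comparable $\pi$-weight. Applying the
Cauchy--Schwarz inequality along the path and summing over $j$ bounds
(\ref{flip}) by the first term of Eq.~(\ref{hbound}).

Next put $p_z=\mu(X=z)$. Let $\zeta$ be a configuration on $[x,R]$ with
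front at $z>x$. Obtain $\zeta'$ from it by a birth at $z+1$, and $\zeta''$
from $\zeta'$ by a death at $z$. Every configuration with front at $z+1$
arises exactly once in this way. Hence
\[
p_{z+1}=\sum_\zeta\pi(\zeta)\,[\lambda f_x(\zeta')+f_x(\zeta'')],\qquad
(1+\lambda)p_z=\sum_\zeta\pi(\zeta)\,[\lambda f_x(\zeta)+f_x(\zeta)].
\]
The triangle inequality for the Euclidean norm gives
$[\sqrt{p_{z+1}}-\sqrt{(1+\lambda)p_z}]^2\le
C[\cE_z(f_x)+\cE_{z+1}(f_x)]$, so that
\[
(1+\lambda)p_z\le(1+\lambda/2)p_{z+1}+C[\cE_z(f_x)+\cE_{z+1}(f_x)].
\]
Summing over $x<z<y-1$ proves Eq.~(\ref{fbound}). \epf

Now start the process from a fixed configuration, and condition it on an
event $\cA$ determined by $\eta_T$. The sure event is allowed. Let $\mu_t$
be the conditioned law at time $t$, and put $K=-\ln\Prob(\cA)$. The
quantities defined above are evaluated at $\mu_t$.

\begin{lemma}\label{balance}
Let $T$ be large and $K\le T$, and let $u_1,u_2$ be integers with
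$0\le u_2-u_1\le5MT$. There exist $x\in[u_1-L,u_1)$, $y\in(u_2,u_2+L]$ and
$s\in(0,\sqrt T)$ such that
\begin{align}
2\int_s^T\cE_{x,y}\,dt&\le H_{x,y}(s)-H_{x,y}(T)+2K+CT^{0.55},
\label{bal}\\
H_{x,y}(s)&\le C\ell^3\sqrt T+\sum_{z=x}^{y-1}
\Big[\kappa\,\mu_s(O_z)+C\mu_s\big(O_z,\,\eta(z)=1\big)\Big].
\label{start}
\end{align}
\end{lemma}

\pf Put $G_t(\eta)=\Prob(\cA\,|\,\eta_t=\eta)$. For $t<T$ the conditioned
process is Markov with rates $c_zr$, where $r=G_t(\eta')/G_t(\eta)$. Set
\[
I_z=\sum_{\eta,\eta'}\mu_t(\eta)\,c_z\,(r\ln r-r+1)\ge0,\qquad
I=\sum_zI_z .
\]
The backward equation for $G_t$ gives $\frac{d}{dt}\mu_t(\ln G_t)=I$.
Since $\mu_0(\ln G_0)=-K$ and $G_t\le1$, we have $\int_0^TI\,dt\le K$.

We first show that, for $y\ge x+2$, $0<t<T$ and $0<\theta\le1/2$,
\begin{equation}
\frac{dH_{x,y}}{dt}\le2I-2\cE_{x,y}
+\frac{I_x+I_y+\cE_x(f_{x-1})+\cE_y(f_x)}{\theta}+C\theta .\label{diff}
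\end{equation}
Let $F=f_x/f_y$, which is positive by irreducibility, and let
$\omega=F(\eta')/F(\eta)$. As
$\mu_t(\partial_t\ln f_x)=\mu_t(\partial_t\ln f_y)=0$, we have
\[
\frac{dH_{x,y}}{dt}=\sum_z\sum_{\eta,\eta'}\mu_t(\eta)\,c_z\,r\ln\omega .
\]
Use the inequality $ru\le(r\ln r-r+1)+e^u-1$ with $u=\theta_z\ln\omega$.
It shows that group $z$ contributes at most $(I_z+B_z)/\theta_z$, where
\[
B_z=\sum_{\eta,\eta'}\mu_t(\eta)\,c_z\,(\omega^{\theta_z}-1).
\]
We take $\theta_z=\theta$ for $z=x,y$, and $\theta_z=1/2$ otherwise. There
are four cases.

If $z<x$, then $\omega=1$ and $B_z=0$.

If $x<z<y$, the move leaves $f_y$ unchanged, and detailed balance gives
$B_z=-\cE_z(f_x)$.

If $z>y$, then
\[
B_z=\sum\pi(\eta)c_zf_y(\eta)\Big[\sqrt{F(\eta)F(\eta')}-F(\eta)\Big]
\le\frac12\sum\pi(\eta)c_zf_y(\eta)\,[F(\eta')-F(\eta)]=0 .
\]
The last equality holds because the $\pi$-average of $F$ over the sites
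$x,\ldots,y-1$ equals one, and group $z$ does not involve these sites.

If $z=x$ or $z=y$, we may replace $\mu_t$ by $\pi f$ in $B_z$, with
$f=f_{x-1}$ or $f=f_x$ respectively. Write $a=f(\eta)$ and $a'=f(\eta')$,
and pair each move with its reverse. For $\omega\ge1$,
\begin{align*}
a(\omega^\theta-1)+a'(\omega^{-\theta}-1)
&=(a-a')(1-\omega^{-\theta})+a(\omega^{\theta/2}-\omega^{-\theta/2})^2\\
&\le2\theta\,|\sqrt a-\sqrt{a'}|\sqrt{a\omega}+\theta^2a\omega\\
&\le(\sqrt a-\sqrt{a'})^2+2\theta^2a\omega .
\end{align*}
Here we used $a-a'\le2\sqrt a\,|\sqrt a-\sqrt{a'}|$,
$0\le1-\omega^{-\theta}\le\theta\ln\omega\le\theta\sqrt\omega$, and
$\sinh\theta u\le\theta\sinh u$ for $u\ge0$. For $\omega<1$ interchange
$\eta$ and $\eta'$. It follows that
\[
B_z\le\cE_z(f)+2\theta^2\sum\pi(\eta)\,c_z\,a\omega .
\]
The last sum is at most $C$. Indeed, for $z=x$ we have
$a\omega=f_{x-1}(\eta)f_x(\eta')/f_x(\eta)\le Cf_x(\eta')$. For $z=y$ we
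have $a\omega=f_y(\eta)F(\eta')$, and averaging over the sites
$x,\ldots,y-2$ turns $F(\eta')$ into $f_{y-1}(\eta')/f_y(\eta')\le C$. This
proves Eq.~(\ref{diff}).

Integrate Eq.~(\ref{diff}) with $\theta=1/2$ for the pair $x_0=u_1-2L$,
$y_0=u_2+2L$. Since $0\le H_{x_0,y_0}\le CT$, we get
\[
\int_0^T(\cE_{x_0,y_0}+I)\,dt\le CT .
\]
Each of the ranges allowed for $x$ and $y$ therefore contains a site $z$
with $\int_0^T[\cE_z(f_{x_0})+I_z]\,dt\le CT/L$. Take these sites as $x$
and $y$. There is also a time $s\in(0,\sqrt T)$ at which
$\cE_{x_0,y_0}\le C\sqrt T$. Now integrate Eq.~(\ref{diff}) from $s$ to
$T$ with $\theta=L^{-1/2}$. By Eq.~(\ref{mono}) its last two terms
contribute at most $CT/\sqrt L$, which gives Eq.~(\ref{bal}). Summing
Eq.~(\ref{hbound}) at time $s$ and using Eq.~(\ref{mono}) gives
Eq.~(\ref{start}). \epf

\subsection{The front advances and gaps close\label{advance}}

\begin{lemma}\label{speed}
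On $\mathbb Z$ there is $\delta>0$ such that $\Prob(X_T\le\delta T)\to0$
as $T\to\infty$, uniformly over initial configurations with $X_0=0$.
\end{lemma}

\pf Fix $p>0$. Let $u\le u'$ be integers of modulus at most $T+1$, and
suppose that $\cA=\{X_T\le u'\}$ has probability at least $p$. We claim
that
\begin{equation}
\int_0^T\Prob(X_t\ge u\,|\,\cA)\,dt\le C_0(u'-u)+o(T),\label{occ}
\end{equation}
where $C_0$ depends only on the rates, and the $o(T)$ term only on the
rates and $p$.

Apply Lemma~\ref{balance} with $u_1=u$ and $u_2=\lceil3MT\rceil$. In any
configuration, at most $1+(y-x)/\ell$ sites $z\in[x,y)$ are occupied and
followed by $\ell$ empty sites. Equation~(\ref{start}) thus gives
\[
H_{x,y}(s)\le\kappa(y-x)+o(T).
\]
At time $T$ every site $z>u'$ is empty with certainty, so that
$h_z=\kappa$. Hence
\[
H_{x,y}(T)\ge\kappa(y-1-u').
\]
As $K$ is bounded and $x\ge u-L$, Eq.~(\ref{bal}) yields
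$2\int_s^T\cE_{x,y}\,dt\le\kappa(u'-u)+o(T)$. By (F),
$\Prob(X_t\ge y-1\,|\,\cA)\to0$ uniformly for $t\le T$. Integrating
Eq.~(\ref{fbound}) over $[s,T]$ now proves Eq.~(\ref{occ}).

We use Eq.~(\ref{occ}) twice. First let $\delta\in(0,1]$ be arbitrary, and
take $u=u'=-\lceil\delta T\rceil$. The right side is $o(T)$. The left side
is at least $\delta T/(2M)-o(T)$, because by (F) the front is unlikely to
reach $u$ before time $\delta T/(2M)$. So $\Prob(\cA)\ge p$ is impossible
for large $T$. Since $p$ was arbitrary,
\begin{equation}
\sup_\eta\Prob(X_t\le-\delta t)\to0\qquad\text{as }t\to\infty .
\label{noretreat}
\end{equation}

Next take $\delta=\min[1,1/(4C_0)]$ and $u'=-u=\lceil\delta T\rceil$. The
right side of Eq.~(\ref{occ}) is at most $T/2+o(T)$. The left side is
$T-o(T)$ by Eq.~(\ref{noretreat}), since
$\Prob(X_t<u\,|\,\cA)\le\Prob(X_t\le-\delta t)/p$. Again
$\Prob(\cA)\ge p$ is impossible for large $T$. \epf

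We write $\|Y\|_3=\langle|Y|^3\rangle^{1/3}$. The function
$e^{\beta d_y}$ in the next lemma was used in Ref.~\cite{bcmrt} for FA-1f
with $q>1/2$. There $d_y$ has a negative instantaneous drift. For general
rates the drift appears only over long times.

\begin{lemma}\label{gaps}
There are $\beta,\gamma>0$ and $C_1\ge1$ such that, on either lattice and
for all $t\ge0$,
\begin{align}
\|e^{-\beta(X_t-X_0)}\|_3&\le C_1e^{-\gamma t},\label{expX}\\
\|e^{\beta d_y(\eta_t)}\|_3&\le C_1\big[1+e^{\beta d_y(\eta_0)-\gamma t}\big].
\label{expd}
\end{align}
The first bound holds whenever $\eta_0$ has a rightmost particle. The
second holds for every nonempty $\eta_0$ and every site $y$ of the
lattice.
\end{lemma}

\pf Let $\Delta$ denote an increment over a time $T_0$. By
Lemma~\ref{speed} and (F), we can choose $T_0$ so that
$\langle\Delta X\rangle\ge3$ for every configuration on $\mathbb Z$. We
shall repeatedly use
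\begin{equation}
e^u\le1+u+\tfrac12u^2e^{|u|}.\label{taylor}
\end{equation}

On the half-line, (F) gives $\langle\Delta X\rangle\ge2$ when the front
lies outside a fixed neighbourhood of the wall. There Eq.~(\ref{taylor})
gives $\langle e^{-b\Delta X}\rangle\le1$ for some $b>0$. Observe the
process at multiples of $T_0$. By optional stopping, a front outside the
neighbourhood never enters it with probability at least $1-e^{-b}$. A
front inside leaves in one step with probability at least $c$. The mean
number of steps spent inside is therefore bounded, and
$\langle X_{jT_0}-X_0\rangle\ge2j-C$. After enlarging $T_0$ we thus have
$\langle\Delta X\rangle\ge3$ on both lattices. We may assume the same for
the mirror image of the model, which belongs to our class.

Suppose now that $d_y(\eta_0)\ge d_*$, with a nearest particle on the left
of $y$. Run a second copy in which all particles to the right of $y$ have
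been deleted. By (F), with probability tending to one as $d_*\to\infty$,
at time $T_0$ the copies agree up to site $y$ and the front of the second
copy has not passed $y$. On this event $\Delta d_y\le-\Delta X$, where $X$
is the front of the second copy. By (F) and the Cauchy--Schwarz
inequality, $\langle\Delta d_y\rangle\le-2$ if $d_*$ is large. If the
nearest particle is on the right, delete the particles on the left and the
wall, and use the mirror image.

For small $\beta$, Eq.~(\ref{taylor}) and (F) now give
\[
\langle e^{-3\beta\Delta X}\rangle\le1-\beta,\qquad
\langle e^{3\beta d_y(\eta_{T_0})}\rangle\le
(1-\beta)e^{3\beta d_y(\eta_0)}+C,
\]
where the constant covers the case $d_y(\eta_0)<d_*$. Iterate these
bounds, and use (F) for the last incomplete time step. \epf

\subsection{Screening by a populated region\label{screen}}

\begin{lemma}\label{screening}
Let $\eta$ and $\eta'$ have rightmost particles and agree on $[0,\infty)$.
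Suppose that $d_y(\eta)\le\ell/4$ for $0\le y\le T$. Then the total
variation distance between the laws of $\eta_T$ and $\eta'_T$, restricted
to $[5L,\infty)$, tends to zero as $T\to\infty$, uniformly in $\eta$ and
$\eta'$.
\end{lemma}

\pf The bound on $d_y$ also holds for $\eta'$ when $\ell\le y\le T$. The
event $O_z$ forces $d_y\ge\ell/2$ at $y=z+\lceil\ell/2\rceil$. By
Eq.~(\ref{expd}), both processes therefore satisfy
\[
\mu_t(O_z)\le Ce^{-3\beta\ell/4}\le T^{-3}
\qquad(L\le z\le7L,\ t\le T).
\]
Apply Lemma~\ref{balance} to each process, without conditioning, with
$u_1=3L$ and $u_2=5L$. Equation~(\ref{start}) gives
$H_{x,y}(s)\le C\ell^3\sqrt T$. Equation~(\ref{bal}) then gives
$\int_{\sqrt T}^T\cE_{x,y}\,dt\le CT^{0.55}$. By Eqs.~(\ref{hbound}) and
(\ref{mono}),
\[
\sum_{z=3L}^{4L}\int_{\sqrt T}^Th_z\,dt\le C\ell^3T^{0.55}.
\]
Add these inequalities for the two processes. We find a single site
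$z\in[3L,4L]$ at which both satisfy
\begin{equation}
\int_{\sqrt T}^Th_z\,dt\le C\ell^3T^{-0.35}.\label{smallh}
\end{equation}

Let $\zeta$ be the configuration on $(z,R]$. Site $z$ influences $\zeta$
only through the rate at which site $z+1$ changes its state. Call this
rate $c^i(\zeta)$ when $\eta(z)=i$. Let $\varrho_t(\zeta)$ be the
conditional probability that $\eta_t(z)=1$ given $\zeta$. The law of
$\zeta$ solves the forward equation of a time-dependent Markov chain in
which site $z+1$ changes at rate
\[
\bar c_t=\varrho_tc^1+(1-\varrho_t)c^0,
\]
and the groups beyond $z+1$ keep their rates. It is thus the one-time law
of that chain.

Define a reference chain by using $\bar c=\varrho c^1+(1-\varrho)c^0$
instead. Then $|\bar c_t-\bar c|\le C|\varrho_t-\varrho|\,\bar c$. Start
both chains at time $\sqrt T$ from the law of $\zeta$. The relative
entropy of their path laws up to time $T$ is
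\[
\int_{\sqrt T}^T\mu_t\Big(\bar c_t\ln\frac{\bar c_t}{\bar c}
-\bar c_t+\bar c\Big)dt
\le C\int_{\sqrt T}^T\mu_t\big[(\varrho_t-\varrho)^2\big]dt
\le C\int_{\sqrt T}^Th_z\,dt .
\]
We used $r\ln r-r+1\le(r-1)^2$ and then Pinsker's inequality. By
Eq.~(\ref{smallh}) and Pinsker's inequality again, the true evolution and
the reference evolution give laws at time $T$ that differ by $o(1)$ in
total variation.

The reference chain is the same for $\eta$ and $\eta'$. By (F), its two
starting laws differ by $o(1)$, because $z\ge3L\gg\sqrt T$. A common
Markov evolution cannot increase this distance. Letting $R\to\infty$
completes the proof. \epf

\subsection{The transfer operator\label{transfer}}

Let $g$ be a bounded Borel function of the configuration seen from the
front. For $X(\eta)=0$ define
\[
\cL_\xi^tg(\eta)=\langle e^{\xi X_t}g(\eta_t)\rangle .
\]
These operators form a semigroup in $t$. We need a norm that expresses
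that $g$ depends little on distant sites. Empty stretches do not screen,
so the norm must take them into account. As in the weak Harris theorem
\cite{hms}, we do this with a Lyapunov weight. For $m\le X(\eta)$ and
$\alpha>0$ put
\[
U_m(\eta)=e^{-\alpha[X(\eta)-m]}\sum_{y=m}^{X(\eta)}
e^{-\alpha(y-m)+\beta d_y(\eta)} .
\]
Let $[g]$ be the least constant such that
$|g(\eta)-g(\eta')|\le[g]\,U_m(\eta)$ whenever $\eta$ and $\eta'$ agree on
$[m,\infty)$ and $m\le X(\eta)$. Let $\cB$ be the Banach space with norm
$\|g\|_\infty+[g]$.

\begin{lemma}\label{contract}
One can fix $\alpha$, $T$ and a constant $C_T$ so that the following hold.

(a) If $t\le T$ and $|\Psi(k)|\le e^{|k|}$, the operator
$g\mapsto\langle\Psi(X_t)g(\eta_t)\rangle$ has norm at most $C_T$ on
$\cB$.

(b) For all real $\phi$,
\begin{equation}
[\cL^T_{i\phi}g]\le\tfrac12[g]+C_T\|g\|_\infty .\label{ly}
\end{equation}
\end{lemma}

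\pf Fix $A\ge1$ with $8C_1e^{-A\gamma/\beta}\le1/4$. Put $\alpha=A/T$,
where $T$ will be large. Let $\eta$ and $\eta'$ have their fronts at $0$
and agree on $[m,\infty)$, with $m=-n\le0$. Write
\[
V=e^{\alpha n}U_m(\eta)\ge1,\qquad
S=\sum_{y=m}^0e^{-\alpha(y-m)}\le\min(V,2T).
\]

We couple $\eta_t$ and $\eta'_t$ by the standard successive maximal
coupling. First match as much probability as possible on $[m,\infty)$,
then as much of the remainder as possible on $[m+1,\infty)$, and so on.
Let $m'$ be the least $k\ge m$ such that the coupled configurations agree
on $[k,\infty)$. For every $k\ge m$, $\Prob(m'>k)$ is then the total
variation distance between the two laws on $[k,\infty)$. By (F), $m'-m$ is
stochastically dominated by a Poisson variable of mean $Mt$.

We estimate the mean of
$|\Psi(X_t)g(\eta_t)-\Psi(X'_t)g(\eta'_t)|$. If $m'>X_t$, then
$(m'-m)+|X_t|>n$. By the Poisson bounds, this event contributes at most
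$C_Te^{-\alpha n}\|g\|_\infty\le C_T\|g\|_\infty U_m(\eta)$. If
$m'\le X_t$, the two fronts coincide, and the difference is at most
$|\Psi(X_t)|\,[g]\,U_{m'}(\eta_t)$. Moreover,
\begin{equation}
U_{m'}(\eta_t)\le e^{-\alpha n}\,e^{2\alpha(m'-m)}\,e^{-\alpha X_t}
\sum_{y=m}^{X_t}e^{-\alpha(y-m)}e^{\beta d_y(\eta_t)} .\label{Ubound}
\end{equation}
For $0<y\le X_t$ we have $d_y(\eta_t)\le X_t$. These terms, even when
multiplied by $e^{|X_t|}$, have total mean at most $C_Te^{-2\alpha n}$. By
(F) and H\"older's inequality, the terms with $y\le0$, multiplied by
$e^{|X_t|}$, have total mean at most $C_Te^{-\alpha n}V$. This proves (a).

For (b) we have $t=T$ and $|\Psi|=1$, and we treat the terms with $y\le0$
more carefully. For large $T$, Eq.~(\ref{expX}) and Jensen's inequality
give
\[
\|e^{-\alpha X_T}\|_3\le(C_1e^{-\gamma T})^{\alpha/\beta}
\le2e^{-A\gamma/\beta}.
\]
Put $J=\|e^{2\alpha(m'-m)}\|_3$. By H\"older's inequality and
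Eq.~(\ref{expd}), the terms with $y\le0$ in Eq.~(\ref{Ubound}) have total
mean at most
\begin{equation}
2C_1e^{-A\gamma/\beta}\,e^{-\alpha n}\,J\,(S+e^{-\gamma T}V).
\label{main}
\end{equation}
We claim that $J(S+e^{-\gamma T}V)\le4V$ when $T$ is large and $n\ge T$.
Since $\alpha T=A$, the Poisson bound shows that each moment of
$e^{\alpha(m'-m)}$ is bounded uniformly in $T$. In particular $J$ is
bounded.

If $V\ge T^2$, the claim follows from $S\le2V/T$.

If $V<T^2$, then $e^{\beta d_y(\eta)}\le e^AT^2$ for $m\le y\le m+T$, and
so $d_y(\eta)\le\ell/4$ there. Lemma~\ref{screening} gives
$\Prob(m'-m>5L)\to0$. As $\alpha L\to0$ and the higher moments are
bounded, $J\le2$ for large $T$. The claim now follows from $S\le V$.

Fix such a $T$. By the choice of $A$, the expression (\ref{main}) is at
most $U_m(\eta)/4$. The contribution $C_Te^{-2\alpha n}$ of the sites
$y>0$ is also at most $U_m(\eta)/4$ once $n$ exceeds some $n_0\ge T$.
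Finally, for $n\le n_0$ the difference to be estimated is at most
$2\|g\|_\infty\le2e^{\alpha n_0}\|g\|_\infty U_m(\eta)$. This proves (b).
\epf

\subsection{Proof of Theorem \ref{th1}\label{finish}}

We first deduce a spectral gap, and then apply the spectral method of
Nagaev and Guivarc'h \cite{hh}. The time $T$ is fixed from now on.

For $n\ge1$ consider the two events, with $j=n$ and $j=n+1$, that $X_T=j$
and the sites $0,\ldots,j$ are all occupied at time $T$. Each has
probability at least some $b_n>0$, uniformly in $\eta$. Indeed, it
suffices to prescribe successive births at $1,\ldots,j$ and no other clock
ring that affects the sites $0,\ldots,j+1$. Let $g_*$ be the value of $g$
on the fully occupied step configuration. On both events,
\[
|g(\eta_T)-g_*|\le\tau_n[g],\qquad
\tau_n=\frac{e^{-\alpha n}}{1-e^{-\alpha}} .
\]
Splitting off a mass $b_n$ from each event, we obtain
\begin{align*}
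\|\cL_{i\phi}^Tg\|_\infty&\le
\big[1-b_n(2-|1+e^{i\phi}|)\big]\|g\|_\infty+2b_n\tau_n[g],\\
\operatorname{osc}(\cL_0^Tg)&\le(1-2b_n)\operatorname{osc}(g)
+4b_n\tau_n[g],
\end{align*}
where $\operatorname{osc}(g)=\sup|g(\eta)-g(\eta')|$.

Fix $\phi_0\in(0,\pi)$. Let $|g|_*$ mean $\|g\|_\infty$ when
$\phi_0\le|\phi|\le\pi$, and $\operatorname{osc}(g)$ when $\phi=0$. With
$\delta_0=2-|1+e^{i\phi_0}|>0$, we have in both cases
\[
|\cL_{i\phi}^Tg|_*\le(1-\delta_0b_n)|g|_*+4b_n\tau_n[g],\qquad
[\cL_{i\phi}^Tg]\le\tfrac12[g]+C_T|g|_* .
\]
For $\phi=0$, the second bound is Eq.~(\ref{ly}) applied to $g-g_*$.
Choose $n$ with $\tau_n\le\delta_0/(32C_T)$, and put
$a=\delta_0b_n/(2C_T)$. Then
\begin{equation}
|\cL_{i\phi}^Tg|_*+a[\cL_{i\phi}^Tg]\le
\big(1-\tfrac12\delta_0b_n\big)|g|_*+\tfrac34a[g].\label{gap}
\end{equation}
This is a strict contraction. Iterating it, and using
Lemma~\ref{contract}(a) for the last incomplete step, gives
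\begin{align}
|\langle e^{i\phi X_t}\rangle|&\le Ce^{-ct}
\qquad(\phi_0\le|\phi|\le\pi),\label{aper}\\
\|\cL_0^tg-\nu(g)\|_\cB&\le Ce^{-ct}\|g\|_\cB .\label{erg}
\end{align}
The constants in Eq.~(\ref{aper}) depend on $\phi_0$. The number $\nu(g)$
is the common point of the nested closed convex hulls of the ranges of the
functions $\cL_0^{jT}g$. The indicator of an event depending on the $n$
sites behind the front has $[g]\le e^{\alpha n}$. The limits $\nu(g)$ for
such indicators are consistent and define a probability law, so
Eq.~(\ref{erg}) proves part (c).

Apply Lemma~\ref{contract}(a) with $\Psi(k)=k^j/j!$. It shows that
$\cL_\xi^s$ is a norm-convergent power series for $|\xi|<1$, uniformly in
$s\le T$. By Eq.~(\ref{erg}), $\cL_0^T$ has the simple eigenvalue $1$, and
the rest of its spectrum lies in a disc of radius less than one. Analytic
perturbation theory \cite{kato} then gives, for small $\xi$, a simple
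eigenvalue $e^{T\Lambda(\xi)}$ of $\cL_\xi^T$ and a rank-one
eigenprojection $\Pi_\xi$. Both are analytic, $\Lambda(0)=0$, $\Pi_01=1$,
and
\[
\|\cL_\xi^t(1-\Pi_\xi)\|\le Ce^{-2ct}.
\]
Each $\cL_\xi^s$ commutes with $\cL_\xi^T$, so it multiplies $\Pi_\xi1$ by
a scalar. This scalar is measurable and multiplicative in $s$, and for
small $\xi$ it is uniformly close to $1$ on $0\le s\le T$. It therefore
equals $e^{s\Lambda(\xi)}$. Choose $\xi_0$ so small that $|\Lambda|\le c$
and $\|\Pi_\xi1-1\|_\infty\le1/2$ on $|\xi|<\xi_0$. Then
\begin{equation}
\cL_\xi^tg=e^{t\Lambda(\xi)}\big[\Pi_\xi g+O(e^{-ct}\|g\|_\cB)\big].
\label{spec}
\end{equation}
Taking $g=1$ proves Eq.~(\ref{cgf}), with
$\psi_\eta(\xi)=\ln[\Pi_\xi1(\eta)]$. Cauchy's estimates, applied to the
logarithm, give the statement on cumulants.

Equation~(\ref{expX}) and Jensen's inequality give $v\ge\gamma/\beta>0$.
If $\sigma^2$ vanished, the variance of $X_t$ would be bounded. Then
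$|\langle e^{i\phi X_t}\rangle|\ge1-\frac12\phi^2\operatorname{Var}X_t
\ge\frac12$ for a fixed small $\phi\neq0$ and all $t$, contrary to
Eq.~(\ref{aper}). Hence $\sigma^2>0$.

It remains to invert the Fourier transform,
\[
P_k(t)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{-i\phi k}
\langle e^{i\phi X_t}\rangle\,d\phi .
\]
Choose $\phi_0<\xi_0$ so that
$|\Lambda(i\phi)-iv\phi+\sigma^2\phi^2/2|\le\sigma^2\phi^2/4$ for
$|\phi|\le\phi_0$. The range $|\phi|\ge\phi_0$ contributes $O(e^{-ct})$ by
Eq.~(\ref{aper}), and so does the error term of Eq.~(\ref{cgf}). For
$\phi=u/(\sigma\sqrt t)$ in the remaining range, Taylor's formula gives
\[
e^{t\Lambda(i\phi)-i\phi vt+\psi_\eta(i\phi)}
=e^{-u^2/2}\Big[1+\frac{\psi_\eta'(0)\,iu}{\sigma\sqrt t}
+\frac{\Lambda'''(0)(iu)^3}{6\sigma^3\sqrt t}\Big]
+O\Big(\frac{1+u^6}{t}\,e^{-u^2/4}\Big).
\]
Integration against $e^{-iu\tilde k}\,du/(2\pi\sigma\sqrt t)$ yields
Eq.~(\ref{llt}). \epf

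\subsection{Transport coefficients and convergence to equilibrium}

We return to A$\leftrightharpoons$A$+$A. Since $\Lambda$ does not depend
on the wall, we may work on $\mathbb Z$. Let $n_t=\eta_t(X_t-1)$. The front
steps forward at rate $D+\varepsilon$ and backward at rate $D+(W-D)n_t$.
Hence
\begin{align*}
\frac{d}{dt}\langle X_t\rangle&=\varepsilon-(W-D)\langle n_t\rangle,\\
\frac{d}{dt}\operatorname{Var}X_t&=2D+\varepsilon
+(W-D)\big[\langle n_t\rangle-2\operatorname{Cov}(X_t,n_t)\big].
\end{align*}
By Eq.~(\ref{spec}), the ratio
$\langle e^{\xi X_t}n_t\rangle/\langle e^{\xi X_t}\rangle$ converges
uniformly for small $\xi$. Its limit is independent of $\eta$, because
$\Pi_\xi$ has rank one. Taking its value and its derivative at $\xi=0$, we
see that $\bar\rho=\lim\langle n_t\rangle$ and
$\chi=\lim\operatorname{Cov}(X_t,n_t)$ exist. Therefore
\begin{equation}
v=\varepsilon-(W-D)\bar\rho,\qquad
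2D_f=2D+\varepsilon+(W-D)(\bar\rho-2\chi).\label{coef}
\end{equation}
The closed master equation of Ref.~\cite{panja} gives these formulas with
$\chi=0$. Its speed is thus exact, while its diffusion coefficient is
exact precisely when $(W-D)\chi=0$. The extra term accounts for the
correlations between steps that were measured in Ref.~\cite{kumar}.

Lemma~\ref{gaps} also settles Conjecture~1 of Ref.~\cite{mst}.

\begin{corollary}
For every $q\in(0,1)$, the FA-1f model on $\mathbb Z$ converges weakly to
$\pi$ from every initial law under which there is almost surely at least
one vacancy.
\end{corollary}

\pf By dominated convergence it suffices to treat a fixed configuration,
which in our language is nonempty. We use two known results. For a
one-dimensional particle system with bounded rates of finite range, every
weak limit point of the law as $t\to\infty$ is stationary
\cite{mountford}. For FA-1f on $\mathbb Z$, every stationary law is a
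mixture of $\pi$ and the point mass on the configuration without vacancies
(Sec.~2 of Ref.~\cite{mst}). By Eq.~(\ref{expd}),
$\limsup_t\Prob(d_0(\eta_t)\ge k)\le C_1^3e^{-3\beta k}$ for every $k$.
Every limit point therefore gives that configuration zero weight, and so
equals $\pi$. Compactness gives convergence. \epf

\section{The Clock Model and the Transient Non-Gaussian Behaviour of
$P_{k_f}(t)$\label{sec3}}

The clock model \cite{ramses} consists of $N\ge2$ clocks with integer
readings. All pairs collide at the same positive rate, and a collision
sets both readings to one more than the larger of the two. Let $X_t$ be
the largest reading. For fixed $N$ no screening estimate is needed,
because finitely many collisions erase the past. Renewal arguments of this
kind are standard for fronts with a fixed number of particles
\cite{cqr2}. We give the application here because it decides how the
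simulations of Ref.~\cite{panja} should be read.

\begin{theorem}\label{th2}
For each fixed $N\ge2$, parts (a) and (b) of Theorem~\ref{th1} hold for
the clock model, with $v>0$, $D_f>0$ and constants that depend on $N$.
\end{theorem}

\pf Let $\cB$ be the space of bounded functions of the unordered readings
measured from $X$, with the supremum norm. The jumps of $X_t$ equal $+1$,
and their rate lies between two positive constants. Hence $\cL_\xi^t$ is
analytic in $\xi$, uniformly for $t\le1$, and $\langle X_t\rangle\ge ct$.

Pick a leading clock. Suppose that during $[0,1]$ it collides once with
each of the other clocks in turn, and that nothing else happens. Then $X$
increases by $N-1$, and the relative readings become
$0,0,-1,\ldots,-(N-2)$, whatever they were before. If this sequence is
preceded by one more collision of the same clock, then $X$ increases by
$N$ and the relative readings are the same. Both events have probability
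bounded below, uniformly in the initial state.

Use them in place of the two events of Sec.~\ref{finish}.
Equation~(\ref{gap}) then holds with $T=1$ and without the terms
containing $[\,\cdot\,]$. The rest of that proof is unchanged. \epf

In particular, the skewness of $P_{k_f}(t)$ is
\[
\frac{\Lambda'''(0)}{(2D_f)^{3/2}}\,t^{-1/2}+O(t^{-3/2}).
\]
The estimates are uniform in the initial state. Equation~(\ref{cgf}) can
therefore be averaged over an ensemble that is aligned after a preliminary
run, as in Ref.~\cite{panja}, and the same conclusion holds for it. The
skewed curve reported there cannot be a long-time scaling form for any
$N$. The Gaussian is reached as $t\to\infty$, with no need to take $N$
large.

\section{Discussion\label{sec4}}

We have shown that the extreme value $k_f(t)$ is asymptotically Gaussian
in the fermionic model for all $D\ge0$ and $\varepsilon,W>0$, in the FA-1f
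model for all $q\in(0,1)$, and in the clock model for all $N\ge2$. In each
case the front forgets its past exponentially fast. Correlations between
its steps enter the diffusion coefficient and the higher cumulants, but
they do not change the form of the limit law. The main new step is
Lemma~\ref{speed}. It derives the advance of the front from detailed
balance, and so replaces the comparison with a contact process that
restricted the parameters in Ref.~\cite{bdt}.

Several questions remain. The proof gives no closed expression for
$\bar\rho$, $\chi$ or $\Lambda'''(0)$, and it does not determine the signs
of the last two. It uses one dimension in an essential way, since an
interval has only two boundary points through which entropy can flow.
Finally, Theorem~\ref{th2} is not uniform in $N$. It does not address the
predicted large-$N$ behaviour of the cumulants \cite{bdmm}, which governs
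how long the skewness of the clock model stays visible.

\end{document}
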